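\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mZ}{\mathcal{Z}}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

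\begin{document}

\title{Global exact controllability of Schr\"odinger maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Schr\"odinger map equation from a flat torus of any dimension to the sphere is globally exactly controllable in every positive time.
If an open set $\omega$ satisfies the geometric control condition, then two smooth maps can be joined by a magnetic field supported in $\omega$ if and only if they are homotopic.
No smallness is assumed.
\end{abstract}

\maketitle

\section{Introduction}
The magnetization of an isotropic ferromagnet with periodic boundary conditions is a map $u(t,\cdot)$ from $\T^d=\R^d/(2\pi\Z)^d$ to the unit sphere $\Sp^2\subset\R^3$.
When damping is neglected, it precesses around the sum of the exchange field $\Delta u$ and an applied magnetic field $h(t,x)\in\R^3$:
\begin{equation}\label{SM}
 \p_tu=u\times(\Delta u+h).
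\end{equation}
This is the Landau--Lifshitz equation, known for $h=0$ as the \textbf{Schr\"odinger map} equation.
Smooth solutions were constructed for short times by Sulem, Sulem and Bardos \cite{SSB} and by Ding and Wang \cite{DW}.
The energy is critical for $d=2$ and supercritical for $d\geq3$.
On $\R^2$, Merle, Rapha\"el and Rodnianski \cite{MRR} proved that smooth solutions can blow up.

We ask which states can be joined by a field that acts only in an open set $\omega\subset\T^d$.
The homotopy class of $u(t,\cdot)$ cannot change, and the question is whether this is the only obstruction.

For other geometric equations the question has been studied when the domain is a circle.
Krieger and Xiang \cite{KX} obtained semi-global controllability of wave maps into spheres.
Coron, Krieger and Xiang \cite{CKX} then proved that global controllability of wave maps into a Riemannian manifold is equivalent to homotopy.
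Coron and Xiang \cite{CX} steered the harmonic map heat flow into a sphere to harmonic maps.
For quasi-linear Hamiltonian Schr\"odinger equations, controllability of small data is due to Baldi, Haus and Montalto \cite{BHM} for $d=1$, and to Iandoli and Niu \cite{IN} for $d\geq2$ under the geometric control condition.
For large data in semilinear equations, see for instance Laurent \cite{Lau}.
Work on the control of ferromagnets, such as \cite{AB,CLT}, concerns special configurations of the damped equation in a uniform field.
To our knowledge, global exact controllability of \eqref{SM} has not been established, even for $d=1$ and large times.

The linearization of \eqref{SM} at a constant map is
\begin{equation}\label{Toy}
 \p_ty=i\Delta y+f,\qquad \supp f(t,\cdot)\subset\omega .
\end{equation}
We say that $\omega$ satisfies the \textbf{geometric control condition} if every half-line $\{x+s\xi:s\geq0\}$, $\xi\neq0$, meets $\omega$.
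For $d=1$, every non-empty open set does.
Under this condition \eqref{Toy} is exactly controllable in any time, by Lebeau's theorem \cite{Leb}.
Three difficulties separate \eqref{SM} from \eqref{Toy}.
\begin{enumerate}
\item In a chart, the nonlinearity is quadratic in $\nabla u$, so it loses a derivative.
\item A classical way to handle large data is to damp the solution until it is near an equilibrium. This takes a long time and requires global existence, which is not available for $d\geq2$.
\item Some homotopy classes contain no equilibrium, for example the maps $\T^2\to\Sp^2$ of degree one \cite{EW}. Around a general smooth solution, we have no unique continuation theorem with which to treat the low frequencies.
\end{enumerate}

\subsection{The main result}
\begin{theorem}\label{t:Main}
Let $d\geq1$ and $T>0$, and let $\omega\subset\T^d$ be an open set satisfying the geometric control condition.
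For $u_{in},u_{end}\in C^\infty(\T^d;\Sp^2)$, the following are equivalent.
\begin{enumerate}
\item The maps $u_{in}$ and $u_{end}$ are homotopic.
\item There is $h\in C_c^\infty((0,T)\times\omega;\R^3)$ such that \eqref{SM} has a unique solution $u\in C^\infty([0,T]\times\T^d;\Sp^2)$ with $u(0)=u_{in}$, and this solution satisfies $u(T)=u_{end}$.
\end{enumerate}
\end{theorem}

In particular, a localized field can keep any smooth datum from blowing up.
Restriction gives boundary controllability, with no topological condition left.

\begin{corollary}\label{t:Boundary}
Let $\Omega\subset\R^d$ be bounded, open and convex, and let $T>0$.
Any two $\Sp^2$-valued maps that are smooth near $\overline\Omega$ are the values at $t=0$ and $t=T$ of a smooth solution of $\p_tu=u\times\Delta u$ on $[0,T]\times\overline\Omega$.
\end{corollary}

The proof gives no bound on the size of $h$.
It does not cover Gilbert damping, and we do not know whether the geometric control condition can be dropped for $d\geq2$.

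\subsection{Ideas of the proof}
We start from the method of Wan and Yang \cite{WY} for hydroelastic waves, which develops that of \cite{BFH,BHM}.
One reduces the linearized operator, at every state near a reference solution, to a model operator plus a remainder of order zero.
One then builds a right inverse of the linearized control problem with tame estimates, and a Nash--Moser theorem takes care of the loss of derivatives.

This method is local.
To travel far we use spin waves, which are known in physics to displace domain walls \cite{YWW}.
Superpose on a map $m$ a wave of frequency $\la\be$, $|\be|=1$, and amplitude $2|b|\la^{-1/2}$.
It adds $4|b|^2\be_j\,m$ to the average of the current $u\times\p_ju$.
Outside $\omega$ we have $\p_tu=\sum_j\p_j(u\times\p_ju)$, so if $|b|$ is constant along $\be$ one expects, as $\la\to\infty$,
\[
 \p_tm-4|b|^2\be\cdot\nabla m=m\times\Delta m .
\]
Waves emitted and absorbed in $\omega$ thus create a drift outside $\omega$.
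The proof has the following steps.
\begin{enumerate}
\item The Nash--Moser argument gives exact controllability near a smooth solution, up to a finite-dimensional correction of the initial state.
\item We construct spin waves that solve the equation outside $\omega$ to any order in $\la^{-1}$.
\item The linearized operator at a spin wave has a coefficient of size $\la$, so the usual energy estimate loses a factor $e^{C\la}$. A normal form and a damping term in $\omega$ give an estimate uniform in $\la$, provided $|b|\leq b_\omega$.
\item The threshold $b_\omega$ depends neither on $m$ nor on a drift that is already present. Repeating the construction therefore produces drifts of any size. They carry each point quickly through $\omega$, where the field performs the homotopy.
\item Brouwer's theorem removes the finite-dimensional correction.
\end{enumerate}

Flushing the state through the control region is the idea of Coron's return method for the Euler equations \cite{Cor}.
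Producing new controls by fast oscillations, and concluding by a degree argument, come from Agrachev and Sarychev \cite{AS} and Shirikyan \cite{Shi}.
We also use escape functions as in Doi \cite{Doi}, a smoothing feedback as in Linares and Rosier \cite{LR}, Russell's passage from damping to control \cite{Rus}, normal forms in the sense of Shatah \cite{Sha}, and the correction of high-order approximate solutions as in Gu\`es \cite{Gue}.

Section \ref{s:Lin} computes the linearized operator, and Section \ref{s:Well} treats its Cauchy problem.
Steps (1), (2) and (3) occupy Sections \ref{s:Control}, \ref{s:Wave} and \ref{s:Reduce}.
The last two steps are in Section \ref{s:Full}.
Appendix \ref{s:App} records the function spaces and the Nash--Moser theorem.

\section{Linearized Schr\"odinger maps}\label{s:Lin}
We need the more general equation
\begin{equation}\label{General}
 \mathbf P(u):=\p_tu+V\cdot\nabla u-u\times(\tau\Delta u+h)=0,
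\end{equation}
where $V(t,x)$ is a smooth real vector field and $\tau\in\R$.

Let $m:[0,T]\times\T^d\to\Sp^2$ be smooth, and let $L=m^*T\Sp^2$.
This is a Hermitian line bundle in which multiplication by $i$ is $m\times\cdot$.
The tangential parts of $\p_t,\p_j$ define a unitary connection $D_t,D_j$, and we put $D^2=\sum_jD_jD_j$.
Products such as $\bar yz$ (a function) and $\bar yz^2$ (a section) are computed in any unit frame.

The map $y\mapsto(y-\sqrt{-1}\,m\times y)/\sqrt2$ identifies $L$ with a subbundle of the trivial bundle $\C^3$.
If $\Pi(t,x)$ is the orthogonal projection onto it, then $D=\Pi\p$.
We write $\|y\|_s$ for the $H^s(\T^d;\C^3)$ norm, $\|y\|=\|y\|_0$, and $\langle y,z\rangle=\int y\bar z\,dx$.

Maps near $m$ are described by sections $z$ of $L$, through the stereographic chart
\[
 u=\pi(m,z):=\frac{(1-|z|^2)m+2z}{1+|z|^2}.
\]
Set $p_t=\frac12\p_tm$, $p_j=\frac12\p_jm$, and $F(z)=2i\bar z/(1+|z|^2)$.

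\begin{lemma}\label{t:Chart}
For $\tau=1$ and $h=0$ we have $\mathbf P(\pi(m,z))=d_z\pi\,\mF(z)$, where
\begin{equation}\label{FDef}
 \mF(z)=(D_t+V\cdot D-iD^2)z+F(z)\sum_j(D_jz+p_j+\bar p_jz^2)^2-4iz\sum_j\bar p_jD_jz+K(z).
\end{equation}
Here $K$ is a polynomial in $z$ with smooth coefficients, and $2K(0)=\p_tm+V\cdot\nabla m-m\times\Delta m$.
\end{lemma}

\begin{proof}
Take a local unit frame of $L$, in which $D_\alpha=\p_\alpha+ia_\alpha$, $\alpha\in\{t,1,\dots,d\}$.
Together with $m$ it defines a moving frame of $\R^3$.
The infinitesimal rotation of this frame acts on the stereographic coordinate as the vector field $k_\alpha(z)=p_\alpha+ia_\alpha z+\bar p_\alpha z^2$.
Hence $\p_\alpha u$ is represented by
\[
 Z_\alpha=\p_\alpha z+k_\alpha(z)=D_\alpha z+p_\alpha+\bar p_\alpha z^2 .
\]
The Christoffel symbol of the sphere is $-2\bar z/(1+|z|^2)$.
The covariant derivative of a vector field along $u$ represented by $Y$ is therefore represented by
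\[
 \p_\alpha Y+k_\alpha'(z)Y-\frac{2\bar zZ_\alpha Y}{1+|z|^2}
 =D_\alpha Y+2\bar p_\alpha zY-\frac{2\bar zZ_\alpha Y}{1+|z|^2}.
\]
Now $u\times\Delta u$ is $i$ times the covariant divergence of $\nabla u$.
Take $\alpha=j$ and $Y=Z_j$, sum over $j$, and expand.
\end{proof}

The linearization of \eqref{FDef} has first-order terms that are not skew-symmetric.
A conjugation removes this defect.
For a real one-form $A$ on $[0,T]\times\T^d$ and a real-linear bundle map $\Theta$ of $L$, put
\[
 D^A=D+iA,\qquad \Delta_A=\sum_jD_j^AD_j^A,\qquad
 P_\fa=D_t^A+V\cdot D^A-i\tau\Delta_A+\Theta,
\]
where $\fa=(A,V,\Theta,\tau)$.
Let $\nu=(1+|z|^2)/2$. Then $U_z=\nu\,d_z\pi$ is a complex-linear isometry from $L$ to $u^*T\Sp^2$.

\begin{lemma}\label{t:Conj}
The derivative of $z\mapsto U_z^{-1}\mathbf P(\pi(m,z))$ in the direction $\nu y$ is $P_\fa y$.
The coefficients $A$ and $\Theta$ are smooth functions of $t,x,\tau,V,h$ and the $2$-jet of $z$.
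\end{lemma}

\begin{proof}
The variation of $u$ is $w=U_zy$.
Let $\nabla^u$ be the connection of $u^*T\Sp^2$.
Since the connection of the sphere is torsion-free and $u\times\cdot$ is parallel, the covariant variation of $\mathbf P(u)$ is
$\nabla^u_tw+V\cdot\nabla^uw-\tau\,u\times\sum_j\nabla^u_j\nabla^u_jw$,
plus terms of order zero coming from the curvature and from $h$.
The connection $U_z^{-1}\nabla^uU_z$ is unitary, so it equals $D+iA$ with $A$ real.
Varying $U_z^{-1}$ adds another term of order zero.
\end{proof}

\section{Well-posedness of the linear system}\label{s:Well}
By compactness of $\T^d\times\Sp^{d-1}$, the geometric control condition gives a real $\chi\in C_c^\infty(\omega)$ and $\ell,c_1>0$ such that
\begin{equation}\label{GCC}
 \frac1\ell\int_0^\ell\chi^2(x+s\xi)\,ds\geq c_1,\qquad x\in\T^d,\ |\xi|=1 .
\end{equation}
We fix $\chi$ for the rest of the paper and put $\omega_0=\{\chi\neq0\}$.
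Define
\[
 \gamma(x,\xi)=-\kappa\int_0^\ell\Big(1-\frac s\ell\Big)\chi^2\Big(x+s\frac\xi{|\xi|}\Big)ds .
\]
Integration by parts and \eqref{GCC} show that, for $0<\kappa\leq\frac12$,
\begin{equation}\label{Escape}
 2\xi\cdot\nabla_x\gamma-\chi^2|\xi|\leq-2c_\omega|\xi|,\qquad c_\omega:=\kappa c_1 .
\end{equation}
Let $G_0$ be a self-adjoint scalar pseudo-differential operator with principal symbol $\gamma$.
We fix $\kappa$ so small that $\sup|\gamma|$ and the norms of $G_0$ on $L^2$ and $H^{1/2}$ are at most $\frac12$.
None of these choices involves $m$.
On sections of $L$ we set
\[
 G=\Pi G_0\Pi,\qquad \Gamma=\chi\Pi(1-\Delta)^{1/2}\Pi\chi\geq0 .
\]
Since $\Gamma y$ vanishes outside $\omega_0$, it may be used as a control.
Below, $\sigma\in C^\infty([0,T];[0,1])$, the norms $|\cdot|_n$ are those of Appendix \ref{s:App}, and $r$ is a large integer depending only on $d$.
Constants $C$ may depend on $m$, $\sigma$ and a bound for $|\fa|_r$.

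\begin{lemma}\label{t:Smooth}
Let $\tau=\pm1$ and $E=1+\tau\sigma G$. Then $\frac12\leq E\leq\frac32$, and smooth sections satisfy
\begin{equation}\label{Kato}
 \frac d{dt}\langle Ey,y\rangle+c_\omega\sigma\|y\|_{1/2}^2
 \leq C\|y\|^2+2\Re\langle(P_\fa+\sigma\Gamma)y,Ey\rangle .
\end{equation}
\end{lemma}

\begin{proof}
The operator $P_\fa-(D_t-i\tau D^2)$ is a covariant derivative along a real vector field plus a term of order zero.
It contributes $O(\|y\|^2)$, and so does $[D_t,E]$.
What remains of the derivative, apart from the source term, is
$\sigma\langle(i[G,D^2]-E\Gamma-\Gamma E)y,y\rangle$.
The operator in parentheses has order one and principal symbol
\[
 2\xi\cdot\nabla_x\gamma-2(1+\tau\sigma\gamma)\chi^2|\xi|\leq-2c_\omega|\xi|,
\]
by \eqref{Escape}.
G\aa rding's inequality gives \eqref{Kato}. The map $m$ and the coefficients $\fa$ affect only $C$.
\end{proof}

\begin{lemma}\label{t:Tame}
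For smooth data and any $\tau\in\R$, the problem $(P_\fa+\sigma\Gamma)y=f$, $y(0)=y_0$, has a unique smooth solution, which is a smooth tame function of $(\fa,f,y_0)$.
With $\mu_k=(1+|\fa|_{2k+r})(\|y_0\|+\|f\|_{L^1L^2})$, we have
\begin{equation}\label{TameOne}
 \sup_t\|y\|_{2k}\leq C_k\big(\|y_0\|_{2k}+\|f\|_{L^1H^{2k}}+\mu_k\big),\qquad k=0,1,2,\dots
\end{equation}
If $\tau=\pm1$, $f=0$, and $\sigma=1$ on some open interval, then for every $\delta>0$,
\begin{equation}\label{TameTwo}
 \|y(T)\|_{2k}\leq\delta\|y_0\|_{2k}+C_{k,\delta}\,\mu_k .
\end{equation}
The same statements hold for $P_\fa-\sigma\Gamma$, solved backward from $t=T$.
\end{lemma}

\begin{proof}
As $\Delta_A$ is symmetric and $\Gamma\geq0$, we have $\frac d{dt}\|y\|^2\leq C\|y\|^2+2\|f\|\|y\|$.
This is the case $k=0$.
Let $v=(1-\Delta_A)^ky$.
The operator $(1-\Delta_A)^k$ commutes with $\Delta_A$, and differs from the fixed operator $(1-D^2)^k$ by a differential operator of order $2k-1$.
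Leibniz' rule and interpolation thus give
\begin{align*}
 \|v\|+\big\|[P_\fa+\sigma\Gamma,(1-\Delta_A)^k]y\big\|&\leq C_k\big(\|y\|_{2k}+|\fa|_{2k+r}\|y\|\big),\\
 \|y\|_{2k}&\leq C_k\big(\|v\|+(1+|\fa|_{2k+r})\|y\|\big).
\end{align*}
The $L^2$ estimate for $v$ and Gronwall's lemma prove \eqref{TameOne}.

For fixed $\fa$, the same commutation gives estimates in $H^{2k}$ for negative $k$.
The adjoint problem has the same form backward in time, so the usual duality argument gives a smooth solution.
Time derivatives are estimated from the equation, at the cost of two space derivatives each.
This is a tame estimate for the norms $|\cdot|_n$, and Theorem \ref{t:NM}(1) shows that the solution map is smooth tame.

For \eqref{TameTwo}, let $\mathcal E=\langle Ev,v\rangle$.
By \eqref{Kato},
\[
 \mathcal E'+c_\omega\sigma\|v\|_{1/2}^2\leq C_k(\mathcal E+\mu_k^2).
\]
By duality $\|v\|_{-2k}\leq C_k\mu_k$, so $\|v\|^2\leq\eta\|v\|_{1/2}^2+C_{k,\eta}\mu_k^2$ for every $\eta>0$.
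Where $\sigma=1$ we obtain $\mathcal E'\leq-R\,\mathcal E+C_{k,R}\mu_k^2$, with $R$ as large as we please.
Elsewhere $\mathcal E'\leq C_k(\mathcal E+\mu_k^2)$.
Integration gives \eqref{TameTwo}.
Finally, reversing time turns $-(P_\fa-\sigma\Gamma)$ into a damped operator of the same class, with $-\tau$ in place of $\tau$.
\end{proof}

\begin{proposition}\label{t:Cauchy}
Smooth solutions of \eqref{General} are determined by their initial value $u_0$.
The set of $(\tau,V,h,u_0)$ for which a smooth solution exists on $[0,T]$ is open in the $C^\infty$ topology.
In the charts $\pi$, the solution is a smooth tame function of these data.
\end{proposition}

\begin{proof}
Let $m$ be a solution, and consider
\[
 (\tau,V,h,z)\mapsto\big(\tau,V,h,\,U_z^{-1}\mathbf P(\pi(m,z)),\,z(0)\big).
\]
Its derivative is triangular. It has a smooth tame inverse by Lemmas \ref{t:Conj} and \ref{t:Tame}, with $\sigma=0$.
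Theorem \ref{t:NM}(2) gives everything except global uniqueness.

Suppose two solutions agree at $t_0$.
Rescale $[t_0,t_0+\eta]$ to $[0,1]$.
As $\eta\to0$, the rescaled $\tau,V,h$ tend to zero, and both solutions tend in $C^\infty$ to the same time-independent map.
By local injectivity they agree for small $\eta$. Uniqueness follows.
\end{proof}

The value $\tau=0$ is allowed here.
Perturbing it shows, in particular, that every smooth map is the initial or the final value of a solution of \eqref{SM} with $h=0$ on a short interval.

\section{Controllability of the linearized system}\label{s:Control}
In this section $m$ solves \eqref{SM} with $h=0$ on $[0,T_1]$, and $L_t$ is the restriction of $L$ to time $t$.
Choose $\sigma\in C_c^\infty((0,T_1);[0,1])$ equal to $1$ on an open interval.
Choose $\rho\in C_c^\infty((0,T_1)\times\omega)$ equal to $1$ on $\supp\sigma\times\supp\chi$.
For $(z_0,h)$ near zero, let $u=\pi(m,z)$ solve \eqref{SM} with field $\rho h$ and $z(0)=z_0$, and put
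\[
 \mathcal C(z_0,h)=z(T_1).
\]
By Proposition \ref{t:Cauchy} this map is smooth tame, and $\mathcal C(0,0)=0$.

\begin{lemma}\label{t:Right}
There is a finite-dimensional space $\mZ\subset C^\infty(L_0)$ such that, for $(z_0,h)$ near zero, the restriction of $\mathcal C'(z_0,h)$ to $\mZ\times C^\infty([0,T_1]\times\T^d;\R^3)$ has a smooth tame family of right inverses.
\end{lemma}

\begin{proof}
By Lemma \ref{t:Conj}, a variation $(\nu y,\tilde h)$ of $(z,h)$ solves $P_\fa y=U_z^{-1}(u\times\rho\tilde h)$.
Given $g\in C^\infty(L_{T_1})$, solve
\[
 (P_\fa-\sigma\Gamma)y=0,\qquad (\nu y)(T_1)=g,
\]
and set $\mK g=(\nu y)(0)$ and $\mathcal Hg=(U_z\sigma\Gamma y)\times u$.
Then $u\times\rho\mathcal Hg=U_z\sigma\Gamma y$, so $\mathcal C'[\mK g,\mathcal Hg]=g$.

Let $S_n$ be the spectral projection of $1-D^2$ onto $[0,n]$, at time $0$ or $T_1$ as appropriate.
With $\mathcal U=\p_{z_0}\mathcal C$,
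\begin{equation}\label{Parametrix}
 \mathcal C'[S_n\mK g,\mathcal Hg]=(1-\mathcal T)g,\qquad \mathcal T=\mathcal U(1-S_n)\mK .
\end{equation}
Put $N_k=1+|\fa|_{2k+r}+|z|_{2k+r}$, and work in a neighborhood of zero on which $N_2$ is bounded.
Lemma \ref{t:Tame} gives
\begin{equation}\label{UK}
 \|\mathcal Ug\|_{2k}\leq C_k(\|g\|_{2k}+N_k\|g\|),\qquad
 \|\mK g\|_{2k}\leq\delta\|g\|_{2k}+C_{k,\delta}N_k\|g\| .
\end{equation}
Split $g=(1-S_{n'})g+S_{n'}g$.
Use \eqref{UK} for $\mK$ with $k=1$ on the first part and with $k=2$ on the second. This yields
\[
 \|\mathcal Tg\|_2\leq C\Big(\delta+\frac{C_\delta}{n'}+\frac{n'}n\Big)\|g\|_2 .
\]
Choose $\delta$, then $n'$, then $n$, so that the right side is at most $\frac12\|g\|_2$.
Let $\mZ$ be the range of $S_n$ at time $0$.

For each $k$, another choice of $\delta$ in \eqref{UK} gives $\|\mathcal Tg\|_{2k}\leq\frac12\|g\|_{2k}+C_kN_k\|g\|_2$.
By induction,
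\[
 \|\mathcal T^jg\|_{2k}\leq2^{-j}\big(\|g\|_{2k}+2jC_kN_k\|g\|_2\big).
\]
The Neumann series therefore inverts $1-\mathcal T$ on smooth sections, with tame estimates.
We conclude by Theorem \ref{t:NM}(1) and \eqref{Parametrix}.
\end{proof}

Let $\Bb$ be the closed unit ball of $\mZ$ for the $L^2$ norm.

\begin{proposition}\label{t:Local}
There are $s>d/2$, $\delta_0>0$, and a map
\[
 \mathfrak q:\{z_0\in C^\infty(L_0):\|z_0\|_s<\delta_0\}\to\Bb,
\]
continuous for the $C^\infty$ topology, with the following property.
The state $\pi(m(0),z_0+\mathfrak q(z_0))$ can be steered to $m(T_1)$ by a field in $C_c^\infty((0,T_1)\times\omega)$.
\end{proposition}

\begin{proof}
By Lemma \ref{t:Right}, Theorem \ref{t:NM}(3) applies at zero to
$(z_0,q,h)\mapsto(z_0,\mathcal C(z_0+q,h))$, where $q\in\mZ$.
Evaluate the local right inverse at $(z_0,0)$, and let $\mathfrak q(z_0)$ be its second component.
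Every neighborhood of zero in $C^\infty(L_0)$ contains a set of the form $\{\|z_0\|_s<\delta_0\}$.
\end{proof}

\section{Construction of spin waves}\label{s:Wave}
A smooth map $u:[0,T]\times\T^d\to\Sp^2$ is a \textbf{$V$-trajectory} if
\[
 f:=\p_tu+V\cdot\nabla u-u\times\Delta u\quad\text{vanishes for }x\notin\omega_0 .
\]
As $f\perp u$, such a map solves \eqref{General} with $\tau=1$ and $h=f\times u$.

Write $x=(x_1,x')$.
Take an open arc $I\subsetneq\T$ and a small ball $O\subset\T^{d-1}$ with $I\times O\subset\omega_0$.
Let $\psi\in C^\infty(\T)$ equal $1$ near $\T\setminus I$ and vanish near the midpoint $x_*$ of $I$.
Let $\beta\in C_c^\infty(O)$, and put $\varphi(x)=\psi(x_1)\beta(x')$.
If $d=1$, omit $O$ and take $\beta=1$.
An \textbf{elementary drift} is a vector field
\[
 X=4a(t)^2\varphi(x)^2\,\be,\qquad a\in C_c^\infty((0,T)),\quad \be=\pm(1,0,\dots,0),
\]
with $a,\psi,\beta$ real.
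We call $\sup|a\varphi|$ its amplitude, and put $t_a=\min\supp a$.

In this section and the next, $V$ is any smooth vector field, $X$ is an elementary drift, and $m$ is a $(V-X)$-trajectory.
The operator $\mF$ is that of \eqref{FDef}, with drift $V$.
We write $D_\be=\be\cdot D$, $p_\be=\be\cdot p$, $V_\be=\be\cdot V$, and
\[
 \la\in\mathbb N,\qquad \ep=\la^{-1/2},\qquad \theta=\la\,\be\cdot x-\la^2t .
\]

The bundle $L$ is trivial over $[0,T]\times(\T\setminus\{x_*\})\times O$.
Integrating in $x_1$, we find a unit section $b_0$ there with $D_\be b_0=i(a^2\varphi^2-\frac12V_\be)b_0$.
Then $b=a\varphi b_0$ extends by zero to a smooth section, and
\begin{equation}\label{bEq}
 X=4|b|^2\be,\qquad 2D_\be b+iV_\be b-2i|b|^2b=0\quad\text{for }x\notin\omega_0 .
\end{equation}
We look for profiles that are finite sums
\begin{equation}\label{Ansatz}
 z=\ep be^{i\theta}+\sum_{l\geq2}\ep^ly^{(l)},\qquad
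 y^{(l)}=y^{(l)}_0+\ep y^{(l)}_1e^{i\theta}+\ep^2\sum_{n\neq0,1}y^{(l)}_ne^{in\theta},
\end{equation}
with smooth sections $y_n^{(l)}(t,x)$ independent of $\ep$.
Such a profile is \emph{admissible} if it vanishes for $t\leq t_a$ and its coefficients with $n\neq0$ are supported in $\supp a\times\supp\varphi$.

\begin{lemma}\label{t:WKB}
For every $J\geq1$ there is an admissible profile such that
\[
 \mF(z)=f_\la+\ep^J\varrho(t,x,\theta,\ep).
\]
Here $f_\la$ is smooth and vanishes for $x\notin\omega_0$.
The section $\varrho$ is smooth up to $\ep=0$, periodic in $\theta$, and zero for $t\leq t_a$.
\end{lemma}

\begin{proof}
Treat $\theta$ as an independent variable, so that $D_t$ becomes $D_t-\la^2\p_\theta$ and $D$ becomes $D+\la\be\p_\theta$.
Then $\mF=\ep^{-4}\mF_2+\ep^{-2}\mF_1+\mF_0$, where $\mF_0$ is \eqref{FDef} with $\theta$ frozen and
\begin{align*}
 \mF_2(z)&=-\p_\theta z-i\p_\theta^2z+F(z)(\p_\theta z)^2,\\
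 \mF_1(z)&=(V_\be-2iD_\be)\p_\theta z+\mathcal G\,\p_\theta z,\\
 \mathcal G&=2F(z)(D_\be z+p_\be+\bar p_\be z^2)-4i\bar p_\be z .
\end{align*}
Up to terms of degree at least three in $(z,D_\be z)$, we have $\mathcal G=4i(p_\be\bar z-\bar p_\be z)+4i\bar zD_\be z$.

Expand $\mF(z)$ in powers of $\ep$. Each coefficient is a trigonometric polynomial in $\theta$.
Say that $z$ has \emph{accuracy} $l$ if, for $x\notin\omega_0$, the mode $0$ of $\mF(z)$ is $O(\ep^l)$, the mode $1$ is $O(\ep^{l-1})$, and the other modes are $O(\ep^{l-2})$.
It suffices to reach accuracy $J+2$, and to let $f_\la$ collect the powers of $\ep$ below $J$.

\emph{The leading term.}
We compute
\[
 \mF(\ep be^{i\theta})=\ep^{-1}\big(2D_\be b+iV_\be b-2i|b|^2b\big)e^{i\theta}
 +\big(K(0)-4|b|^2p_\be\big)+4\bar p_\be b^2e^{2i\theta}+O(\ep).
\]
Outside $\omega_0$, the first bracket vanishes by \eqref{bEq}, and the second because $m$ is a $(V-X)$-trajectory.
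The symmetry $(\ep,\theta)\mapsto(-\ep,\theta+\pi)$ shows that the mode $0$ is even in $\ep$.
So $\ep be^{i\theta}$ has accuracy $2$.

\emph{The linearization.}
Every profile \eqref{Ansatz} satisfies
\begin{equation}\label{zExp}
 z=\ep be^{i\theta}+\ep^2y_0^{(2)}+O(\ep^3),\qquad
 \p_\theta z=i(\ep b+\ep^3y_1^{(2)})e^{i\theta}+O(\ep^4).
\end{equation}
Let $y=y_0+\ep y_1e^{i\theta}+\ep^2\sum_{n\neq0,1}y_ne^{in\theta}$.
Write $\equiv$ for equality up to $O(\ep)$ and up to $O(1)$ terms of mean zero in $\theta$.
We have $F'(z)y=2i(\bar y-\bar z^2y-2|z|^2\bar y)+O(|z|^4|y|)$, so \eqref{zExp} gives
\begin{align*}
 \ep^{-4}\mF_2'(z)y\equiv{}&\ep^{-2}\Big(\sum_{n\neq0,1}i(n^2-n)y_ne^{in\theta}-2ib^2\bar y_0e^{2i\theta}\Big)\\
 &-\ep^{-1}\big(2ib^2\bar y_1+4i|b|^2y_1\big)e^{i\theta}+2i|b|^4y_0-2ib^2\bar y_2,\\
 \ep^{-2}\mF_1'(z)y\equiv{}&\ep^{-1}\big(2D_\be y_1+iV_\be y_1-4b(p_\be\bar y_0-\bar p_\be y_0)\big)e^{i\theta}\\
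 &-4|b|^2D_\be y_0-8\Re(\bar by_1)p_\be,\\
 \mF_0'(z)y\equiv{}&(D_t+V\cdot D-iD^2+\Theta_0)y_0 .
\end{align*}
Here $\Theta_0$ is a smooth real-linear bundle map determined by $m$ and $V$.
The right sides do not depend on the correctors $y^{(l)}$.

\emph{The induction.}
Suppose that $z$ is admissible with accuracy $l\geq2$.
Let $\varrho_0$, $\varrho_1$ and $\varrho_n$ $(n\neq0,1)$ be the coefficients of $\ep^l$, $\ep^{l-1}e^{i\theta}$ and $\ep^{l-2}e^{in\theta}$ in $\mF(z)$.
They are smooth on $[0,T]\times\T^d$ and vanish for $t\leq t_a$.
Except for $\varrho_0$, they are supported in $\supp a\times\supp\varphi$.
The segment from $z$ to $z+\ep^ly$ consists of profiles \eqref{Ansatz}.
Hence $z+\ep^ly$ has accuracy $l+1$ provided that, outside $\omega_0$,
\begin{align}
 i(n^2-n)y_n&=2i\delta_{n2}b^2\bar y_0-\varrho_n\qquad(n\neq0,1),\label{ModeN}\\
 \big(2D_\be+iV_\be-4i|b|^2\big)y_1-2ib^2\bar y_1&=4b(p_\be\bar y_0-\bar p_\be y_0)-\varrho_1,\label{ModeOne}\\
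 \big(D_t+(V-X)\cdot D-iD^2+\Theta_0+2i|b|^4\big)y_0&=2ib^2\bar y_2+8\Re(\bar by_1)p_\be-\varrho_0.\label{ModeZero}
\end{align}

Given $y_0$, define $y_n$ by \eqref{ModeN}.
Solve the linear ordinary differential equation \eqref{ModeOne} in $x_1\in\T\setminus\{x_*\}$, with value zero at a fixed point.
Multiply the solution by $\psi$, and call the result $y_1$.
Then \eqref{ModeOne} holds outside $I\times O$, and all these coefficients have the required support.

At each time, $y_1$ and $y_2$ are affine functions of $y_0$.
Their linear parts are bounded on every $H^k$ and smooth in $t$.
Thus \eqref{ModeZero} is a bounded perturbation of the equation in Lemma \ref{t:Tame}.
Duhamel iteration gives a smooth solution with $y_0(0)=0$, and it vanishes for $t\leq t_a$.
This completes the induction.
\end{proof}

\section{Reduction of the linearized operator at a spin wave}\label{s:Reduce}
Let $z$ be given by Lemma \ref{t:WKB}, now regarded as a function of $(t,x)$.
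Constants $C$ may depend on $m,V,X,J$, but not on $\la$.
Exponents $M$ do not depend on $J$, because the $k$-th space derivatives of $z$ are $O(\la^k)$.

By \eqref{zExp}, the section $Z_j=D_jz+p_j+\bar p_jz^2$ equals $i\ep^{-1}\be_jbe^{i\theta}+p_j+O(\ep)$. Hence
\[
 \sum_jZ_j^2=-\la b^2e^{2i\theta}+2i\la^{1/2}p_\be be^{i\theta}+O(1),\qquad
 2F(z)Z_j=-X_j+O(\ep).
\]
Differentiating \eqref{FDef}, we find $\mF'(z)+\Gamma=P+Q$, where
\begin{equation}\label{PQ}
\begin{aligned}
 P&=D_t+(V-X)\cdot D-iD^2+\Gamma,\\
 Qy&=-2i\la e^{2i\theta}b^2\bar y+4\la^{1/2}e^{i\theta}b(\bar p_\be y-p_\be\bar y)+\ep B\cdot Dy+\Theta y .
\end{aligned}
\end{equation}
The complex vector field $B$ and the real-linear map $\Theta$ are bounded uniformly in $\la$, and their $k$-th space derivatives are $O(\la^k)$.

Put $\Lambda_k=(1-D^2)^k$, and define
\[
 \|y\|_{\mathcal X^k}=\|\Lambda_ky\|_{L^\infty L^2}+\|\Lambda_ky\|_{L^2H^{1/2}},\qquad
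 \|f\|_{\mathcal Y^k}=\|\Lambda_kf\|_{L^2H^{-1/2}} .
\]
The spaces $\mathcal X^k$, $\mathcal Y^k$ are the completions of the smooth sections.
By interpolation,
\begin{equation}\label{Interp}
 \|y\|_{L^2H^{2k}}\leq\eta\|y\|_{\mathcal X^k}+C_k\eta^{-4k}\|y\|_{\mathcal X^0},\qquad 0<\eta<1 .
\end{equation}
Finally, set
\[
 b_\omega=(c_\omega/24)^{1/2}.
\]
This number is independent of $m$ and $V$.

\begin{lemma}\label{t:Uniform}
Suppose that $|b|\leq b_\omega$ and that $\la$ is large.
For smooth $f$, the problem $(P+Q)y=f$, $y(0)=0$, has a unique smooth solution, and
\begin{equation}\label{Uniform}
 \|y\|_{\mathcal X^k}\leq C_*\|f\|_{\mathcal Y^k}+C_k\la^{M_k}\|f\|_{\mathcal Y^0},
\end{equation}
with $C_*$ independent of $k$ and $\la$.
If $f$ vanishes for $t\leq t_a$, so does $y$.
\end{lemma}

\begin{proof}
Let $y$ be a smooth solution.
Lemma \ref{t:Smooth}, with $\sigma=1$ and $E=1+G$, gives
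\begin{equation}\label{Start}
 \frac d{dt}\langle Ey,y\rangle+c_\omega\|y\|_{1/2}^2\leq C\|y\|^2+2\Re\langle f-Qy,Ey\rangle .
\end{equation}

\emph{The last three terms of $Q$.}
If two frequencies add up to $\pm\la\be$, one of them has size at least $\la/2$. Thus
\[
 \la^{1/2}\Big|\int e^{i\theta}w_1w_2\,dx\Big|\leq C\big(\|w_1\|_{1/2}\|w_2\|+\|w_1\|\|w_2\|_{1/2}\big).
\]
Multiplication by $\bar B$ is uniformly bounded for the norms $\|w\|$ and $\|w\|_1+\la\|w\|$.
Interpolation gives $\|\bar Bw\|_{1/2}\leq C(\|w\|_{1/2}+\la^{1/2}\|w\|)$.
The last three terms of $Q$ therefore contribute to \eqref{Start} at most
\begin{equation}\label{Easy}
 C\ep\|y\|_{1/2}^2+C\|y\|_{1/2}\|y\| .
\end{equation}

\emph{The resonant part of the first term.}
Introduce the scalar functions $v=\bar by$ and $v'=\bar bEy$.
The first term of $Q$ contributes $4\Im\mathcal I$, where, with unitary Fourier coefficients,
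\[
 \mathcal I=\la\int e^{-2i\theta}vv'\,dx=\la e^{2i\la^2t}\sum_{\xi+\xi'=2\la\be}\hat v(\xi)\hat v'(\xi').
\]
Write $\mathcal I=\mathcal I_1+\mathcal I_2$, where $\mathcal I_1$ is the sum over $|\xi-\la\be|\leq\la/2$.
In that sum $|\xi|,|\xi'|\geq\la/2$, so $|\mathcal I_1|\leq2\|v\|_{1/2}\|v'\|_{1/2}$.
The commutator of $(1-\Delta)^{1/4}$ with a smooth function is bounded on $L^2$. Hence
\[
 \|v\|_{1/2}\leq b_\omega\|y\|_{1/2}+C\|y\|,\qquad
 \|v'\|_{1/2}\leq\tfrac32b_\omega\|y\|_{1/2}+C\|y\| .
\]
By the choice of $b_\omega$,
\begin{equation}\label{Res}
 4|\mathcal I_1|\leq\tfrac12c_\omega\|y\|_{1/2}^2+C\|y\|_{1/2}\|y\| .
\end{equation}

\emph{The normal form.}
On the remaining frequencies,
\[
 \Phi:=|\xi|^2+|\xi'|^2-2\la^2=2|\xi-\la\be|^2\geq c\,(\la+|\xi|+|\xi'|)^2 .
\]
Define
\[
 \mN(v,v')=\la e^{2i\la^2t}\sum_{\substack{\xi+\xi'=2\la\be\\ |\xi-\la\be|>\la/2}}\frac{i}{\Phi}\,\hat v(\xi)\hat v'(\xi').
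\]
This symmetric form satisfies
\begin{equation}\label{NBound}
 |\mN(w,w')|\leq C\min\big(\la^{-1}\|w\|,\|w\|_{-1}\big)\|w'\| .
\end{equation}
With $g=(\p_t-i\Delta)v$ and $g'=(\p_t-i\Delta)v'$, differentiation gives
\[
 \frac d{dt}\mN(v,v')=\mathcal I_2+\mN(g,v')+\mN(v,g').
\]
Write $B\cdot Dy=D\cdot(By)-(\operatorname{div}B)y$ in \eqref{PQ}.
Then $(D_t-iD^2)y$ is a sum of two terms.
One has $H^{-1}$ norm at most $C(\|y\|+\|f\|_{-1/2})$, and the other has $L^2$ norm at most $C\la\|y\|$.
For $S=\bar b$ or $S=\bar bE$, the operator $(\p_t-i\Delta)S-S(D_t-iD^2)$ has order one and does not depend on $\la$.
So $g$ and $g'$ split in the same way, and \eqref{NBound} yields
\begin{equation}\label{NonRes}
 \Big|\frac d{dt}\mN(v,v')-\mathcal I_2\Big|\leq C\big(\|y\|+\|f\|_{-1/2}\big)\|y\| .
\end{equation}

For large $\la$, the energy $\mathcal E=\langle Ey,y\rangle-4\Im\mN(v,v')$ is comparable to $\|y\|^2$.
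Insert \eqref{Easy}, \eqref{Res} and \eqref{NonRes} in \eqref{Start}, and use Young's inequality:
\[
 \mathcal E'+\tfrac14c_\omega\|y\|_{1/2}^2\leq C\mathcal E+C\|f\|_{-1/2}^2 .
\]
Thus $\|y\|_{\mathcal X^0}\leq C\|f\|_{\mathcal Y^0}$, uniformly in $\la$.
Uniqueness and the last assertion of the lemma follow too.

\emph{Higher norms and existence.}
Since $\Lambda_k$ commutes with $D^2$, we have $\|[P+Q,\Lambda_k]y\|\leq C_k\la^{2k+1}\|y\|_{2k}$.
Apply the last estimate to $\Lambda_ky$, and absorb the commutator by \eqref{Interp}.
This proves \eqref{Uniform}.

The same proof works for $P+\vartheta Q$, uniformly in $0\leq\vartheta\leq1$.
By Lemma \ref{t:Tame} and the case $\vartheta=0$, the inverse $P^{-1}$ exists and is bounded from $\mathcal Y^k$ to $\mathcal X^k$.
Also $Q$ is bounded from $\mathcal X^k$ to $\mathcal Y^k$.
The a priori estimate shows that $1+\vartheta QP^{-1}$ is bounded below on $\mathcal Y^k$, uniformly in $\vartheta$.
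By the continuity method it is invertible for $\vartheta=1$.
The resulting solution lies in every $\mathcal X^k$, and the equation makes it smooth in time.
\end{proof}

In what follows, a \emph{family} is indexed by $q$ in a closed finite-dimensional ball $\Bb$, and depends continuously on $q$ in the $C^\infty$ topology.

\begin{proposition}\label{t:Remove}
Let $V$ be smooth, let $X$ be an elementary drift of amplitude at most $b_\omega$, and let $(m_q)$ be a family of $(V-X)$-trajectories on $[0,T]$.
For all $s$ and $\delta>0$ there is a family $(u_q)$ of $V$-trajectories such that
\[
 u_q=m_q\quad\text{for }t\leq t_a,\qquad \sup_q\|u_q(T)-m_q(T)\|_{H^s}<\delta .
\]
\end{proposition}

\begin{proof}
As $\Bb$ is contractible, $b_0$ can be chosen continuously in $q$.
The profiles of Lemma \ref{t:WKB} then form a family, and all constants are uniform in $q$.
We drop the index.

We seek $u=\pi(m,z+y)$ with $\mF(z+y)=f_\la-\Gamma y$ and $y(0)=0$.
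By Lemma \ref{t:Chart}, such a map is a $V$-trajectory.
The equation for $y$ is
\begin{equation}\label{Fixed}
 y=-(P+Q)^{-1}\big(\ep^J\varrho+\mR(y)\big),\qquad \mR(y)=\mF(z+y)-\mF(z)-\mF'(z)y .
\end{equation}
By \eqref{FDef}, $\mR(y)$ is a smooth function of $(t,x,y,Dy)$ that vanishes to second order at $(y,Dy)=0$.
Its derivatives grow polynomially in $\la$.

Fix $k_0$ with $2k_0>\max(s,d/2+2)$.
On the unit ball of $\mathcal X^{k_0}$, the estimates \eqref{Moser} in $H^{2k_0-1/2}$ give
\begin{equation}\label{Quad}
 \|\mR(y)-\mR(\tilde y)\|_{\mathcal Y^{k_0}}
 \leq C\la^M\big(\|y\|_{\mathcal X^{k_0}}+\|\tilde y\|_{\mathcal X^{k_0}}\big)\|y-\tilde y\|_{\mathcal X^{k_0}} .
\end{equation}
For any $k$, the only term in $\Lambda_k\mR(y)$ with $2k+1$ derivatives on $y$ is $(\p\mR/\p Dy)\cdot D\Lambda_ky$.
Its coefficient has $C^1_x$ norm at most $C\la^M\|y\|_{\mathcal X^{k_0}}$.
Since $y$ is bounded in $C^2_x$, the Gagliardo--Nirenberg inequalities bound the other terms in $L^2$ by $C_{k,\la}(1+\|y\|_{2k})$.
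Therefore
\begin{equation}\label{Top}
 \|\mR(y)\|_{\mathcal Y^k}\leq C\la^M\|y\|_{\mathcal X^{k_0}}\|y\|_{\mathcal X^k}+C_{k,\la}\big(1+\|y\|_{L^2H^{2k}}\big),
\end{equation}
where $C$ and $M$ do not depend on $k$.

Put $M'=M+M_{k_0}+1$, and choose $J>2(M'+M_{k_0}+2k_0)$.
For large $\la$, \eqref{Uniform} and \eqref{Quad} show that the right side of \eqref{Fixed} is a contraction of the ball of radius $\la^{-M'}$ in $\mathcal X^{k_0}$.
The iterates $y^n$, starting from zero, are smooth and vanish for $t\leq t_a$.
Take $\la$ so large that also $C_*C\la^{M-M'}\leq\frac14$.
Then \eqref{Uniform}, \eqref{Top} and \eqref{Interp} give, for every $k$,
\[
 \|y^{n+1}\|_{\mathcal X^k}\leq\tfrac12\|y^n\|_{\mathcal X^k}+C_{k,\la}.
\]
The fixed point is therefore smooth, with bounds uniform in $q$.
These bounds and uniqueness in the ball imply that it is continuous in $q$.

At $t=T$ the profile has no oscillating terms, so $\|z(T)\|_{2k_0}\leq C\la^{-1}$.
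Also $\|y(T)\|_{2k_0}\leq C\la^{-M'}$.
It remains to take $\la$ large.
\end{proof}

\section{Controllability of the full Schr\"odinger map equation}\label{s:Full}
We first prove approximate controllability for families of targets.

\begin{proposition}\label{t:Approx}
Let $H_q:[0,1]\times\T^d\to\Sp^2$, $q\in\Bb$, be a family of smooth homotopies with $H_q(0)=u_{in}$.
For all $s$ and $\delta>0$ there is $\tau_0>0$ with the following property.
If $0<\tau<\tau_0$, there is a family $(u_q)$ of solutions of \eqref{SM} on $[0,\tau]$, with fields in $C_c^\infty((0,\tau)\times\omega)$, such that
\[
 u_q(0)=u_{in},\qquad \sup_q\|u_q(\tau)-H_q(1)\|_{H^s}<\delta .
\]
\end{proposition}

\begin{proof}
\emph{A flow that carries every point through $\omega_0$.}
By \eqref{GCC}, each circle $\T\times\{x'\}$ meets $\omega_0$.
We can thus choose finitely many functions $\varphi_l=\psi_l\beta_l$ as in Section \ref{s:Wave} so that the sets $\{\beta_l=1\}$ cover $\T^{d-1}$.
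Let $\be_+=(1,0,\dots,0)$.
Under the flow of $\varphi_l^2\be_+$, a point with $\beta_l(x')=1$ moves at unit speed while it is outside $\omega_0$.
It therefore visits $\omega_0$ within time $2\pi$.

Choose real functions $a_1^+,a_1^-,a_2^+,a_2^-,\dots$ in $C_c^\infty((0,1))$, supported in disjoint intervals arranged in this order, with $\int(a_l^\pm)^2=2\pi$.
Put
\[
 W(t,x)=\sum_l\big(a_l^+(t)^2-a_l^-(t)^2\big)\varphi_l(x)^2\,\be_+ .
\]
Its flow $\phi_t$ satisfies $\phi_1=\mathrm{id}$, and every orbit visits $\omega_0$.

\emph{Performing the homotopy.}
Let $0\leq\zeta\in C_c^\infty((0,1))$ equal $1$ on an open interval containing the supports of all the $a_l^\pm$.
Define
\[
 \vartheta(t,x)=\frac{\int_0^t\zeta(t')\chi^2(\phi_{t'}x)\,dt'}{\int_0^1\zeta(t')\chi^2(\phi_{t'}x)\,dt'},\qquad
 m_q^0(t,\phi_tx)=H_q(\vartheta(t,x),x).
\]
The denominator is positive, $m_q^0(0)=u_{in}$, and $m_q^0(1)=H_q(1)$.
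Moreover $f_q=(\p_t+W\cdot\nabla)m_q^0$ vanishes outside $\supp\zeta\times\omega_0$.
So $m_q^0$ solves \eqref{General} with $\tau=0$, drift $W$ and field $f_q\times m_q^0$.

Keep the drift, the field and the initial value, and let $\tau>0$ be small.
By Proposition \ref{t:Cauchy} and compactness of $\Bb$, there is $\tau_0$ such that, for $\tau<\tau_0$, the solutions $m_q^\tau$ exist on $[0,1]$, form a family, and end within $\delta/3$ of $H_q(1)$ in $H^s$.
The maps $m_q^\tau(t/\tau)$ are $V$-trajectories on $[0,\tau]$, with $V=\tau^{-1}W(t/\tau)$.

\emph{Removing the drift.}
Fix such a $\tau$.
Splitting each term of $V$ into many equal parts, write
\[
 V=-(X_1+\dots+X_N)
\]
with elementary drifts of amplitude at most $b_\omega$.
Apply Proposition \ref{t:Remove} $N$ times, with error $\delta/(3N)$, removing one $X_j$ at each step.
This is possible because $b_\omega$ does not depend on the trajectories obtained in the earlier steps.
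We get a family $(u_q)$ of $0$-trajectories that end within $2\delta/3$ of $H_q(1)$.
They solve \eqref{SM} with fields $h_q$ supported in $[0,\tau]\times\supp\chi$.
Near $t=0$ they coincide with $m_q^\tau(t/\tau)$, so $h_q$ vanishes there.

\emph{Switching off the field.}
Let $\zeta_1\in C^\infty([0,1])$ equal $1$ near $0$ and vanish near $1$.
On $[\tau-\eta,\tau]$, multiply $h_q$ by $\zeta_1((t-\tau+\eta)/\eta)$, and rescale this interval to $[0,1]$.
As $\eta\to0$, the data of the rescaled problem \eqref{General} tend in $C^\infty$ to $(0,0,0,u_q(\tau))$, uniformly in $q$.
By Proposition \ref{t:Cauchy}, for small $\eta$ the modified solutions exist, form a family, and end within $\delta/3$ of $u_q(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Main}]
A smooth solution is a homotopy, so (2) implies (1).
Assume (1).
Choose $T_1\in(0,T)$ so small that \eqref{SM} with $h=0$ has a solution $m$ on $[0,T_1]$ with $m(T_1)=u_{end}$.
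Let $\Bb,s,\delta_0,\mathfrak q$ be given by Proposition \ref{t:Local}.

The maps $u_{in}$ and $m(0)$ are homotopic, hence smoothly homotopic.
Follow such a homotopy by $\vartheta\mapsto\pi(m(0),\vartheta q)$, and reparametrize to make the junction smooth.
This gives a family $H_q$ with $H_q(1)=\pi(m(0),q)$, $q\in\Bb$.
Apply Proposition \ref{t:Approx} with $\delta$ small.
For each $\tau<\tau_0$, we can steer $u_{in}$ in time $\tau$ to the states
\[
 \pi\big(m(0),z_0(q)+q\big),\qquad \|z_0(q)\|_s<\delta_0,
\]
where $q\mapsto z_0(q)$ is continuous into $C^\infty(L_0)$.
By Brouwer's theorem, the map $q\mapsto\mathfrak q(z_0(q))$ has a fixed point in $\Bb$.
For this $q$, Proposition \ref{t:Local} steers the state just reached to $u_{end}$ in time $T_1$.
The two fields vanish near the junction, so the concatenated solution is smooth.

We have joined $u_{in}$ to $u_{end}$ in every time in $(T_1,T_1+\tau_0)$.
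The same argument, with smaller times, joins $u_{end}$ to itself in some time $T_2\in(0,\tau_0)$.
There is an integer $n\geq0$ with $T-nT_2\in(T_1,T_1+\tau_0)$.
Appending $n$ such loops gives the total time $T$.
Uniqueness is part of Proposition \ref{t:Cauchy}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{t:Boundary}]
After a translation and a parabolic scaling, both maps are smooth on a convex open set $\Omega'$ with $0\in\Omega\Subset\Omega'\subset(-1,1)^d$.
Let $\zeta\in C_c^\infty(\Omega';[0,1])$ equal $1$ on $\overline\Omega$.
Composing the maps with $x\mapsto\zeta(x)x$ extends them from $\overline\Omega$ to null-homotopic maps on $\T^d$.
The set $\omega=\T^d\setminus\overline\Omega$ satisfies the geometric control condition.
Apply Theorem \ref{t:Main} and restrict the solution to $\overline\Omega$.
\end{proof}

\appendix
\section{Function spaces and the Nash--Moser theorem}\label{s:App}
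\subsection{Function spaces and product estimates}
For $s>0$ and a smooth function $\Psi$ with $\Psi(x,0)=0$, we use the standard bounds
\begin{equation}\label{Moser}
 \|vw\|_s\leq C\big(\|v\|_{L^\infty}\|w\|_s+\|v\|_s\|w\|_{L^\infty}\big),\qquad
 \|\Psi(\cdot,v)\|_s\leq C_\Psi\|v\|_s .
\end{equation}
The second holds on bounded sets of $L^\infty$, with $C_\Psi$ controlled linearly by finitely many derivatives of $\Psi$.

Smooth sections over $\T^d$ are graded by their Sobolev norms.
Over $[0,T]\times\T^d$, a time derivative counts as two space derivatives:
\[
 |y|_n=\sum_{2j+|\alpha|\leq n}\sup|\p_t^j\p_x^\alpha y| .
\]
These graded spaces are tame in the sense of \cite{Ham}.
Indeed, the projection $\Pi$ and a Seeley extension in time exhibit them as tame direct summands of spaces of periodic functions, where one uses Fourier series.
Nonlinear differential operators and restriction to a fixed time are smooth tame maps.

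\subsection{The Nash--Moser theorem}
A continuous map $\Psi$ between graded spaces is \emph{tame} if each point has a neighborhood on which $|\Psi(v)|_n\leq C_n(1+|v|_{n+r'})$ for all large $n$, with $r'$ independent of $n$.
It is \emph{smooth tame} if it is smooth and it and all its derivatives are tame.

\begin{theorem}[Hamilton {\cite[Theorems II.3.1.1, III.1.1.1 and III.1.1.3]{Ham}}]\label{t:NM}
All spaces below are tame.
\begin{enumerate}
\item If a smooth tame family of invertible linear maps has a tame family of inverses, then the family of inverses is smooth tame.
\item Let $\Psi$ be smooth tame near $v_0$. If $\Psi'(v)$ is invertible for $v$ near $v_0$, with a smooth tame family of inverses, then $\Psi$ is invertible near $v_0$, with a smooth tame inverse.
\item If $\Psi'(v)$ has only a smooth tame family of right inverses, then $\Psi$ has a smooth tame right inverse, defined near $\Psi(v_0)$ and sending $\Psi(v_0)$ to $v_0$.
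\end{enumerate}
\end{theorem}

In (1) it is enough to check locally uniform tame estimates for the inverses.
Their continuity then follows from the identity $A^{-1}-B^{-1}=A^{-1}(B-A)B^{-1}$.

\end{document}
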